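\documentclass[12pt]{article}

\usepackage{a4wide}
\usepackage{amssymb, amsmath, amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
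\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Ver}{\mathrm{Ver}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\corank}{corank}

\begin{document}

\title{Central vanishing and Heegner points\\ in ring class towers of function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be an imaginary quadratic extension of a global function field of odd
characteristic $p$, and let $A/K$ be an ordinary abelian variety of any
dimension. For every prime $\fp$, with at most $\dim A$ exceptions, we show that
for $100\%$ of the ring class characters $\chi$ of $\fp$-power conductor,
$L(A,\chi,s)$ vanishes at $s=1$ to exactly the order forced by functional
equations. This determines the growth of $p$-Selmer ranks in the ring class
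tower, and is an analogue of the anticyclotomic case of Mazur's growth number
conjecture. For elliptic curves we deduce that $100\%$ of the character
components of the higher Heegner points are non-zero, and that the Mordell--Weil
rank in the anticyclotomic tower is asymptotic to the degree.
\end{abstract}

\section{Introduction}

\subsection{Basic notations}

Let $k$ be a global function field of odd characteristic $p$, let $\infty$ be a
place of $k$, and let $\OO_k$ be the ring of functions with no other pole. Let
$K/k$ be a quadratic extension in which $\infty$ does not split, and let $\OO_K$
be the integral closure of $\OO_k$ in $K$. The absolute Galois group of a field
$F$ is written $\Gal_F$, and $\tau$ is an element of
$\Gal_k\smallsetminus\Gal_K$.

We fix a prime $\fp\subset\OO_k$ and write $S$ for the set of places of $K$
above it. Let $K_n$ be the ring class field of the order
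$\OO_n=\OO_k+\fp^n\OO_K$, and put
\[
G_n=\Gal(K_n/K)\cong\Pic(\OO_n),\qquad h_n=|G_n|,\qquad G=\varprojlim G_n .
\]
Then $h_n\asymp|\fp|^n$, and the inertia group of each $\fP\in S$ is open in $G$.
We fix a decomposition $G=\Delta\times\Gamma$, where $\Delta$ is finite and
$\Gamma$ is a countably infinite product of copies of $\ZZ_p$
\cite[Prop.~2.1]{Breuer04}. A {\em character} of $G$ is continuous of finite
order, with values in $\bar\QQ$. We embed $\bar\QQ$ in $\CC$ and in $\bar\QQ_p$.

Let $A/K$ be an abelian variety. We call $A$ {\em ordinary} if
$|A[p](\bar K)|=p^{\dim A}$. This is a condition on the generic fibre only, and
it holds for every non-isotrivial elliptic curve. Tensor the category of abelian
varieties over $K$ with $\bar\QQ$ and adjoin the images of idempotents. The
result is semisimple, so $A$ is a sum of {\em simple factors} $M=(A,e)$, with $e$
a primitive idempotent of $\End(A)\otimes\bar\QQ$. Each $M$ has an $L$-function,
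a dual $M^t=(A^t,e^t)$, a conjugate $M^\tau$, and twists $M(\chi)$, which are
cut out of Weil restrictions. The functional equation relates $L(M,s)$ to
$L(M^t,2-s)$. We call $M$ {\em self-dual} if $M^t\cong M^\tau$. In that case
these two $L$-functions coincide, and the functional equation has a sign $\pm1$.

Let $\rho(A,\chi)$ be the number of simple factors of $A(\chi)$, counted with
multiplicity, which are self-dual of sign $-1$. Then
\[
\ord_{s=1}L(A,\chi,s)\ \geq\ \rho(A,\chi),
\]
and we call $\chi$ {\em minimal} for $A$ if equality holds. All implied constants
may depend on $A$, $K$ and $\fp$.

\subsection{Main results}

Mazur \cite{Mazur} conjectured that the growth of the rank of an elliptic curve
in an anticyclotomic tower is explained by signs of functional equations, and is
accounted for by Heegner points. Over number fields this was established through
the work of Vatsal \cite{Vatsal} and Cornut \cite{Cornut}; see also \cite{CV}.
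Their methods concern $\mathrm{GL}_2$.

Breuer \cite{Breuer04,Breuer07} carried Cornut's argument over to function
fields. From his Andr\'e--Oort theorem for products of Drinfeld modular curves he
deduced that higher Heegner points generate a group of infinite rank. Related
results are in \cite{BreuerIm,CIK,Vigni}. In characteristic $p$, however, this
is far from determining the growth of the rank. In a $\ZZ_p$-extension all
characters of a given level are conjugate, so one non-vanishing character is
enough. In our tower a character of $G_n$ has only $O(n)$ conjugates, while
$h_n$ is exponential in $n$. As far as we know, minimality was not known for a
positive proportion of the characters, even for elliptic curves.

We prove minimality for almost all characters, in every dimension. The theorem
applies to {\em admissible} primes $\fp$, see Definition \ref{admissible}. A
prime above which $A$ has good ordinary reduction is admissible, and at most
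$\dim A$ primes of $\OO_k$ are not admissible.

\begin{theorem}\label{Main}
Let $A/K$ be an ordinary abelian variety, and let $\fp$ be admissible for $A$.
\begin{itemize}
\item[(a)] All but $O(h_n/n)$ of the characters of $G_n$ are minimal for $A$.
\item[(b)] We have
\[
\corank_{\ZZ_p}\Sel_{p^\infty}(A/K_n)=\sum_{\chi\in\hat G_n}\rho(A,\chi)+O(h_n/n).
\]
\item[(c)] For every $f$ in a $p$-adically open and dense subset of
$\Hom(G,\ZZ_p)$, all but finitely many of the characters $\zeta^f$, with
$\zeta\in\mu_{p^\infty}(\bar\QQ)$, are minimal for $A$.
\end{itemize}
\end{theorem}

In the setting of Heegner points we can dispense with admissibility and pass
from Selmer groups to rational points. Let $H_n\subset K_n$ be the fixed field
of the image of $\Pic(\OO_k)$.

\begin{theorem}\label{Heegner}
Let $E/k$ be an elliptic curve of conductor $\fn\cdot\infty$, with split
multiplicative reduction at $\infty$. Suppose that all primes dividing $\fn$
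split in $K$, and let $\fp$ be any prime not dividing $\fn$.
\begin{itemize}
\item[(a)] For all but $O(h_n/n)$ of the characters $\chi$ of $\Gal(H_n/K)$, the
function $L(E/K,\chi,s)$ has a simple zero at $s=1$, and the $\chi$-component of
the Heegner point with the same conductor as $\chi$ is non-zero.
\item[(b)] The rank of $E(H_n)$, the rank of its subgroup generated by traces of
Heegner points, and the corank of $\Sel_{p^\infty}(E/H_n)$ are all of the form
\[
\big(1+O(1/n)\big)\,[H_n:K].
\]
\end{itemize}
\end{theorem}

For general $A$ we do not construct points, so Theorem \ref{Main} bounds the
Mordell--Weil rank only from above. We do not make the constants explicit.

The proof uses neither modular curves nor equidistribution until
Section~\ref{HeegnerSection}. If too many twists vanish, then some Selmer class
deforms in every direction of $G$. This forces a relation in the multiplicative
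group of $K\otimes k_\fp$ (Proposition~\ref{reciprocity}). In characteristic $p$
the terms of this relation are Serre--Tate parameters, and these carry an action
of the {\em global} Galois group. Conjugating the relation produces an
isomorphism between $M(\chi)^t$ and $M(\chi)^\tau$. Repeating the argument over
the dual numbers shows that the zero is simple. Non-ordinary primes $\fp$ are
reached by an estimate on wild ramification (Lemma~\ref{deep}).

Several of the ideas have precedents. The obstruction to deforming a Selmer class
is a $p$-adic height, as in Mazur--Tate \cite{MT} and Nekov\'a\v r \cite{Nekovar};
such heights were studied in characteristic $p$ by Papanikolas \cite{Pap}. The
use of the Galois action on $p$-power division points in place of transcendence
theory is in the spirit of Voloch \cite{Voloch}, and the homotheties in
Lemma~\ref{orbit} are found by an argument of Serre. Lemma~\ref{deep} is a
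quantitative relative of the results of Coates and Greenberg \cite{CG} on deeply
ramified fields. The main results that we quote are Tsuzuki's minimal slope
theorem \cite{Tsuzuki}, the comparison theorem of Kato, Trihan and Vauclair
\cite{KT,TV}, and, for Theorem~\ref{Heegner}, Qiu's Gross--Zagier formula
\cite{Qiu}.

\section{Some preliminaries}

From now on $A/K$ is ordinary. The letter $L$ denotes a finite extension of
$\QQ_p$ which contains the values of the characters, and the coefficients of the
idempotents, under discussion. A functor from abelian varieties to $L$-vector
spaces is extended to $M=(A,e)$ by taking the image of $e$. The Frobenius and
Verschiebung isogenies are written $\Fr$ and $\Ver$.

\subsection{Selmer groups and orders of vanishing}

Let $F\supset K$ be a field, and let $R$ be a finite $\Gal_F$-module killed by
$p^m$, with Pontryagin dual $R^\vee$. Put
\[
A_R=A[p^m]\otimes R=\Hom(R^\vee,A[p^\infty]).
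\]
Cohomology of group schemes is flat cohomology. We define $H^1(F,A_R)$ for a
$\ZZ_p$-lattice $R$ by passing to the limit, and for a $\QQ_p$-vector space by
inverting $p$. Suppose that $\Gal_F$ acts trivially on $R$. For finite $R$, a
class is {\em Kummer} if every element of $R^\vee$ maps it to zero in $H^1(F,A)$.
This notion passes to lattices and vector spaces in the same way.

Let $d:\Gal_K\to\ZZ_p$ cut out the constant $\ZZ_p$-extension. For $j=1,2$ put
$R_j=L[\eps]/(\eps^j)$ and $R_j^\circ=\OO_L[\eps]/(\eps^j)$. For a character
$\chi$ of $G$, cutting out the field $K_\chi$, let $R_j(\chi)$ be $R_j$ with
$\Gal_K$ acting through $\chi\cdot(1+\eps d)$. We define
$\Sel(A,R_j^\circ(\chi))$ as the group of classes over $K$ which become Kummer
over $K_x^\ur K_\chi$ for every place $x$. It is finitely generated over $\OO_L$.
It is saturated in $H^1$, because the Tate modules of the groups $H^1(F,A)$ are
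torsion-free. Inverting $p$ gives $\Sel(A,R_j(\chi))$, and
\begin{equation}\label{decomp}
\corank\Sel_{p^\infty}(A/K_n)=\sum_{\chi\in\hat G_n}\dim_L\Sel(A,R_1(\chi)).
\end{equation}

\begin{proposition}\label{comparison}
Let $M$ be a simple factor of $A$, and let $r=\ord_{s=1}L(M(\chi),s)$. Then
\[
\min(j,r)\leq\dim_L\Sel(M,R_j(\chi))\leq r\qquad(j=1,2).
\]
\end{proposition}

\begin{proof}
Let $K'/K$ be a finite Galois extension over which $\chi$ is trivial and $A$ is
semistable. Let $C$ be the curve of $K'$ and $\mathcal A/C$ the connected N\'eron
model. Let $Z\subset C$ be a non-empty, finite, Galois-stable set containing the
bad and the ramified places. By \cite[Thm.~1.2]{TV}, which refines
\cite[Prop.~5.13]{KT}, the flat cohomology of the $\mathcal A[p^m]$ vanishing at
$Z$ is canonically isomorphic, as a system of complexes on the \'etale site of
$C$, to the syntomic complex. The latter is the fibre of a map $1-\varphi$
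between two crystalline complexes, $\varphi$ being Frobenius divided by $p$.
After inverting $p$, both compute the compactly supported rigid cohomology
$H^i_c$ of the Dieudonn\'e isocrystal on $C\smallsetminus Z$, see \cite{KT}.

Tensor with the \'etale sheaf given by $1+\eps d$, which comes from $\FF_p$, take
$H^1$, and invert $p$. On the flat side the fibres over $Z$ contribute nothing,
by weights, and the Kummer sequence of $\mathcal A$ identifies the result with
the Selmer group over $K'$. On the other side $H^0_c=0$, so we obtain the kernel
of $\varphi-1-c\eps$ on $H^1_c\otimes_{\QQ_p}R_j$, for some $c\neq0$. This is
isomorphic to the kernel of $(\varphi-1)^j$ on $H^1_c\otimes_{\QQ_p}L$.

Everything is functorial, so we may pass to the summand defined by $e$ and
$\chi$. By the trace formula \cite{ELS}, the generalized $1$-eigenspace of
$\varphi$ on this summand has dimension $r$. Indeed, $H^2_c$ has weight $3$ and
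the omitted Euler factors have weights at most $1$, so neither affects the order
at $s=1$.
\end{proof}

\subsection{Serre--Tate parameters}\label{STsection}

For a field $F$ of characteristic $p$, put
\[
U_F=\varprojlim_m\,(F^\sep)^\times/(F^\sep)^{\times p^m},\qquad U=U_K .
\]
We write this torsion-free $\ZZ_p$-module additively. Its $\Gal_F$-invariants
form the $p$-adic completion of $F^\times$, and
$H^1(\Gal_F,U_F)=T_p\mathrm{Br}(F)$. If $F/K$ is separable, for instance if $F$
is a completion of $K$, then $U\to U_F$ is injective.

Let $T$ and $T'$ be the Tate modules of the \'etale quotients of $A[p^\infty]$
and $A^t[p^\infty]$. The multiplicative part of $A[p^\infty]$ is
$\Hom(T',\mu_{p^\infty})$. Over $K^\sep$, extensions of $\QQ_p/\ZZ_p$ by
$\mu_{p^\infty}$ have no non-trivial automorphisms and are classified by $U$. So
$A[p^\infty]$ is described, functorially, by $T$, $T'$ and a $\Gal_K$-equivariant
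bilinear map
\[
\kappa:T\times T'\longrightarrow U .
\]
With a suitable sign convention, $A^t[p^\infty]$ is described by the transpose of
$\kappa$; compare \cite{Katz}.

Over a separably closed field, the \'etale part of $A_R$ has cohomology only in
degree $0$, the multiplicative part only in degree $1$, and $\kappa$ is the
connecting map. Hence $H^1(F,A_R)$ is the group of pairs
\begin{equation}\label{pairs}
c\in Z^1(\Gal_F,T\otimes R),\quad z\in\Hom(T',U_F\otimes R),\qquad
gz-z=\kappa(c(g),\cdot),
\end{equation}
modulo the pairs $(\partial a,\kappa(a,\cdot))$ with $a\in T\otimes R$. Let
$(c',z')$ be such a pair for $A^t$ and a module $R'$. The Weil pairing is trivial
on the product of the multiplicative parts, and is evaluation between a
multiplicative and an \'etale part. So the cup product of the two classes is
represented, up to sign, by the cocycle
\begin{equation}\label{cup}
\xi(g)=z(c'(g))+z'(c(g))+\kappa(c(g),c'(g))\ \in\ U_F\otimes R\otimes R'.
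\end{equation}

Suppose that $A$ has good ordinary reduction at $x$, that $R$ is unramified at
$x$, and that $(c,z)$ is Kummer over $K_x^\ur$. Then the class extends over the
valuation ring of $K_x^\ur$. Thus $c$ vanishes on inertia, and the values of
$\kappa$ and $z$ lie in the completed group of units of $K_x^\ur$, tensored with
the coefficients.

\subsection{Monodromy and admissible primes}

Put $V(M)=e(T\otimes L)$, so that $V(M^t)=e^t(T'\otimes L)$. These are not both
zero, since $A$ is ordinary. We call $M$ {\em mixed} if both are non-zero.

\begin{proposition}\label{monodromy}
Let $M$ and $M'$ be simple factors of ordinary abelian varieties over $K$.
\begin{itemize}
\item[(i)] $V(M)$ is zero or absolutely irreducible. If $V(M)\cong V(M')\neq0$,
then $M\cong M'$.
\item[(ii)] If $M$ is mixed, then $\kappa$ is non-zero on $V(M)\times V(M^t)$,
and the inertia group of some place has infinite image on $V(M)$.
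\end{itemize}
\end{proposition}

\begin{proof}
We may assume that $M$ and $M'$ are both factors of $A$. On the locus of good
ordinary reduction, the overconvergent $F$-isocrystal of $A$ is semisimple
\cite{Pal}. Its endomorphisms, and those of $A[p^\infty]$ up to isogeny, are given
by $\End(A)\otimes\QQ_p$ \cite{deJong,Kedlaya}. Tsuzuki \cite[\S1.3]{Tsuzuki}
proves that the part of minimal slope of an irreducible overconvergent
$F$-isocrystal on a curve is irreducible, and that every non-zero map between two
such parts extends to an isomorphism of the isocrystals. Hence $T\otimes\QQ_p$ is
semisimple, and $\End(A)\otimes\QQ_p$ maps onto its algebra of Galois
endomorphisms. This gives (i).

Let $M$ be mixed. If $\kappa$ vanished on $V(M)\times V(M^t)$, the $p$-divisible
group of $M$ would split into its \'etale and multiplicative parts. But its
endomorphism algebra is $e(\End(A)\otimes L)e=L$. Finally, let $D$ be the
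irreducible constituent of the isocrystal of $A$ to which $M$ belongs. If all
inertia groups had finite image on $V(M)$, then the unit-root part of $D$ would
be overconvergent \cite{Tsuzuki98}. By the minimal slope theorem it would equal
$D$, and $M$ would not be mixed.
\end{proof}

\begin{definition}\label{admissible}
The prime $\fp$ is {\em admissible} for $A$ if, for every mixed simple factor $M$
of $A$, the inertia group of some place $x\notin S$ has infinite image on $V(M)$.
\end{definition}

There are at most $\dim A$ mixed factors, and by Proposition \ref{monodromy} each
of them excludes at most one prime. If $A$ has good ordinary reduction at the
places of $S$, then $T$ is unramified there, so $\fp$ is admissible. Note that
$M^t$ is isomorphic to a simple factor of $A$ whenever $M$ is one, because $A$ is
isogenous to $A^t$.

\subsection{Three local lemmas}

\begin{lemma}\label{orthogonal}
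Let $R$ and $R'$ be lattices, unramified at $x$, with an invariant pairing
$R\times R'\to\ZZ_p$. If $v\in H^1(K_x,A_R)$ and $v'\in H^1(K_x,A^t_{R'})$ become
Kummer over $K_x^\ur$, then $v\cup v'=0$ in $T_p\mathrm{Br}(K_x)=\ZZ_p$.
\end{lemma}

\begin{proof}
Write $R/p^m=P_0/P_1$, where the $P_i$ are free $\ZZ$-modules of finite rank on
which $\Gal_{K_x}$ acts through a finite unramified quotient. Then $A_{R/p^m}$ is
the kernel of the isogeny $A\otimes P_1\to A\otimes P_0$. The image of $v$ in
$H^1(K_x,A\otimes P_1)$ dies over $K_x^\ur$. By \cite[I.3.8]{ADT} it is therefore
killed by the order $b$ of the geometric component group of $A$. So $bv$ modulo
$p^m$ comes from a point of $A\otimes P_0$. In the same way a fixed multiple
$b'v'$ comes from a point for the dual isogeny. Such classes are orthogonal, so
$bb'(v\cup v')\equiv0\bmod p^m$ for all $m$.
\end{proof}

\begin{lemma}\label{multiplicative}
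Let $F$ be the completion of a finite separable extension of $K_x^\ur$ over which
$A$ is semistable. There is a quotient $T'_0$ of $T'$, with trivial action of
$\Gal_F$, such that every equivariant $z:T'\to U_F$ for which $(0,z)$ is Kummer
factors through $T'_0$.
\end{lemma}

\begin{proof}
Let $\tilde A/\OO_F$ be the Raynaud extension, so that $A$ is the analytic
quotient of $\tilde A_F$ by a constant lattice. Let $B$ be its abelian quotient,
and let $\cF$ be the quotient of the formal group of $B$ by its maximal
multiplicative subgroup over $\OO_F$. The multiplicative part
$\bigcup_m\ker\Fr^m$ of $A_F[p^\infty]$ maps onto that of $\cF_F$. The kernel is
the generic fibre of the maximal multiplicative subgroup of $\tilde A[p^\infty]$.
We let $T'_0$ be its character group. As the residue field is algebraically
closed, $\Gal_F$ acts trivially on $T'_0$. We must show that $z$ dies in the
cohomology of the Frobenius kernels of $\cF_F$.

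Put $F_m=F^{1/p^m}$. The kernel of $H^1(F,\ker\Fr^m)\to H^1(F,A)$ is
$A(F_m)/A(F)=\tilde A(F_m)/\tilde A(F)$, and the transition maps are
multiplication by $p$. The group $B(F_m)/B(F)$ is represented by formal points.
So the image of $z$ is given by formal points $y_m\in\cF(F_m)$ with
\[
y_m\equiv p^iy_{m+i}=\Ver^i(\Fr^iy_{m+i})\pmod{\cF(F)}\qquad\text{for all }i.
\]
The coordinates of $\Fr^iy_{m+i}$ lie in the maximal ideal of $F_m$. The special
fibre of $\cF$ has no multiplicative part, so some power of $\Ver$ is zero on its
Lie algebra. This power, and each of its Frobenius twists, raises the valuation
of a formal $F_m$-point by at least $p^{-m}$. Letting $i\to\infty$, we see that
$y_m$ lies in the closed subgroup $\cF(F)$.
\end{proof}

The next lemma says that after a very wild twist, every reduction type behaves
approximately like good ordinary reduction.

\begin{lemma}\label{deep}
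For each $N$, the following holds for all characters $\chi$ of $G$ of
sufficiently large order. Let $\fP\in S$ and $R=R_j^\circ(\chi)/p^N$. If
$(c,z)\in H^1(K_\fP,A_R)$ becomes Kummer over $K_\fP^\ur K_\chi$, then $p^2c$ is
a coboundary.
\end{lemma}

\begin{proof}
Let $F$ be the splitting field of $T/p^N$ over $K_\fP^\ur$, and put $F'=FK_\chi$.
The extension $F'/F$ is cyclic and totally ramified, of degree $ap^m$ with
$p\nmid a$, and $m$ tends to infinity with the order of $\chi$. In characteristic
$p$ its positive upper ramification breaks satisfy $u_{i+1}\geq pu_i$
\cite{Schmid}. So the last lower break is at least
$ap^{m-1}(u_m-u_{m-1})\geq ap^{2m-3}$. If $\sigma\in\Gal(F'/F)$ has order $p$, it
follows that
\[
\ord_F(\sigma y/y-1)\geq p^{m-3}\qquad\text{for all }y\in F'^\times .
\]
Thus, in a fixed projective embedding, $\sigma P$ is close to $P$, uniformly for
$P\in A(F')$. Morphisms of projective varieties are Lipschitz for the chordal
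metric, so $\sigma P-P$ is uniformly close to $0$. The isogeny $\Ver^N$ onto $A$
is \'etale, so it has an inverse on a ball around $0$, given by power series over
$K_\fP$. For large $m$ we conclude that $\sigma$ acts trivially on the cokernel
of $\Ver^N$ on $F'$-points.

This cokernel is the image of $A(F')$ in $\Hom(\Gal_{F'},T/p^N)$. Lifting
$\sigma$ to $\Gal_F$, we get $c(\sigma g\sigma^{-1})=c(g)$ for $g\in\Gal_{F'}$.
The cocycle relation gives $c(\sigma g\sigma^{-1})=\zeta c(g)$, where
$\zeta=\chi(\sigma)$ has order $p$. Hence $(\zeta-1)c$ is inflated from
$\Gal(F'/K_\fP)$. In this group $\sigma$ is central, because $F'$ is the
compositum of $F$ with an abelian extension of $K_\fP$. As $\sigma$ acts on
$T\otimes R$ by $\zeta$, the cohomology of the group is killed by $\zeta-1$. So
$(\zeta-1)^2c$ is a coboundary.
\end{proof}

\subsection{Counting characters}

Let $O$ be the ring of integers of a fixed finite extension of $\QQ_p$ over which
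the simple factors of $A$ and the characters of $\Delta$ are defined. The ring
$\Lambda=O[[\Gamma]]$ is a profinite local domain. It is not noetherian.

\begin{lemma}\label{counting}
Let $0\neq\Theta\in\Lambda$.
\begin{itemize}
\item[(i)] There is a constant $B$ such that $\ord_p\chi(\Theta)\leq B$ for all
but $O(h_n/n)$ characters $\chi$ of $G_n$.
\item[(ii)] For fixed $N$, only $O(h_n/n^2)$ characters of $G_n$ have order at
most $N$.
\item[(iii)] For every $f$ in an open dense subset of $\Hom(G,\ZZ_p)$, the
numbers $\ord_p\zeta^f(\Theta)$ are bounded, apart from finitely many $\zeta$.
\end{itemize}
\end{lemma}

\begin{proof}
The map $(\OO_K\otimes\OO_{k,\fp})^\times\to G$ has kernel
$\OO_K^\times\OO_{k,\fp}^\times$, and its image has finite index $b$. Fix
$\fP\in S$. For $g\in G$ choose a preimage $y$ of $g^b$, and let $\nu(g)$ be the
$\fP$-component of $(y/\tau y)^{|\fp|^2-1}$. This defines a homomorphism
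$\nu:G\to1+\fP\OO_{K,\fP}$. It is injective on $\Gamma$, and it maps the kernel of
$G\to G_n$ into $1+\fP^n\OO_{K,\fP}$.

The group $1+\fP\OO_{K,\fP}$ is the product of the groups
$(1+\beta\varpi^l)^{\ZZ_p}$. Here $\varpi$ is a uniformizer, $p\nmid l$, and
$\beta$ runs through an $\FF_p$-basis of the residue field. Let $f_1,f_2,\ldots$
be the corresponding coordinates of $\nu$. Since
$(1+\beta\varpi^l)^{p^m}=1+\beta^{p^m}\varpi^{lp^m}$, every finite linear
combination $f$ of the $f_i$ has the following property:
\begin{equation}\label{linear}
\text{$f$ modulo $p^m$ factors through $G_n$ whenever $n\geq C_fp^m$.}
\end{equation}
Two of the $f_i$ are linearly independent. By (\ref{linear}) they yield a
subgroup of $\hat G_n$ whose $N!$-torsion has index $\gg n^2$. This proves (ii).

For (i) we may scale $\Theta$ so that it is non-zero modulo the maximal ideal of
$O$. Let $\FF$ be the residue field. For some $s$, the image of $\Theta$ in
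$\FF[[t_1,\ldots,t_s]]$ under $\gamma\mapsto\prod_{i\le s}(1+t_i)^{f_i(\gamma)}$ is
non-zero. It remains non-zero after the substitution $t_i=t^{p^{n_i}}$, if the
$n_i$ increase fast enough, since a single monomial then has least degree. Put
$f=\sum p^{n_i}f_i$, and let $\lambda$ be the order at $t=0$ of the resulting
series.

For any character $\chi$, let $\Theta_\chi(t)$ be the image of $\Theta$ under
$\gamma\mapsto\chi(\gamma)(1+t)^{f(\gamma)}$. Its reduction does not depend on
$\chi$. So $\Theta_\chi$ is a unit times a distinguished polynomial of degree
$\lambda$. Distinct $p$-power roots of unity satisfy $\ord_p(\zeta-\zeta')\leq1$.
Hence
\[
\ord_p(\chi\zeta^f)(\Theta)=\ord_p\Theta_\chi(\zeta-1)\leq\lambda
\]
for all but at most $\lambda$ values of $\zeta$. Now average over $\chi\in\hat G_n$
and $\zeta\in\mu_{p^m}$, where $m$ is as large as (\ref{linear}) allows. The
proportion of characters with $\ord_p\chi(\Theta)>\lambda$ is at most
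$\lambda/p^m=O(1/n)$.

By Weierstrass preparation, the conclusion of (iii) holds whenever the image of
$\Theta$ under $\gamma\mapsto(1+t)^{f(\gamma)}$ is non-zero. Viewing $\Theta$ as a
measure, this means that some moment $\int f^i\,d\Theta$ is non-zero. That
condition is open, and we have just found one $f$ satisfying it. It is dense
because the moments are polynomials along every line through this $f$.
\end{proof}

\section{Deformations of Selmer classes}

Fix an embedding $\iota:k^\sep\to k_\fp^\sep$. If $\fp$ does not split in $K$, we
choose $\tau$ in the decomposition group of $\iota$. The embeddings
$\iota_1=\iota$ and $\iota_2=\iota\tau$ induce the places $\fP_1,\fP_2$ of $S$,
which may be equal, and they determine decomposition groups
$D_\fP\subset\Gal_K$.

\subsection{A Selmer functor}

Let $R$ be a finite $p$-primary $\Gal_K$-module whose action factors through
$G\times\ZZ_p$, the second factor being given by $d$. Consider triples
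$(c,z,(a_\fP)_{\fP\in S})$, where $(c,z)$ is as in (\ref{pairs}) over $K$, such
that
\begin{itemize}
\item $(c,z)$ is Kummer over $K_x^\ur$ for all $x\notin S$;
\item $a_\fP\in T\otimes R$ and $c(g)=ga_\fP-a_\fP$ for all $g\in D_\fP$.
\end{itemize}
Let $\fS(A,R)$ be the group of these triples, modulo those of the form
$(\partial a,\kappa(a,\cdot),(a)_{\fP})$. We extend $\fS$ to lattices and vector
spaces as before.

\begin{lemma}\label{functor}
The functor $\fS(A,\cdot)$ is left exact, and its values on finite modules are
finite.
\end{lemma}

\begin{proof}
Each class has a unique representative with $a_{\fP_1}=0$. The modules $T$, $T'$
and $U$ are flat over $\ZZ_p$. Moreover, the Kummer condition can be tested after
enlarging $R$, because characters of a submodule extend. This gives left
exactness.

For finiteness we may therefore take $R$ simple. After an extension $K'/K$ of
degree prime to $p$, we are reduced to $R=\FF_p$. There are finitely many choices
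for the $a_\fP$, and the usual $p$-Selmer group is finite \cite{Milne70}. So it
suffices to show that our classes have finite image in each $H^1(K'_x,A)$, and
zero image for almost all $x$. Away from $S$ this is \cite[I.3.8]{ADT}. Above $S$
the classes come from $H^1(K'_x,\ker\Fr)$, so their images are killed by $\Fr$. By
local duality \cite[III.7.8]{ADT}, the kernel of $\Fr$ on $H^1(K'_x,A)$ is dual to
the cokernel of $\Ver$ in $A^t(K'_x)$. This is finite, because $\Ver$ is \'etale
and $A^t(K'_x)$ is compact.
\end{proof}

For $f\in\Hom(G,\ZZ_p)$, let $R_j(\chi)[\delta]$ be the module with $\delta^2=0$
and action $\chi(1+\eps d)(1+\delta f)$. We say that an element of
$\fS(M,R_j(\chi))$ {\em deforms} if it lifts to $\fS(M,R_j(\chi)[\delta])$ for
every $f$.

\begin{proposition}\label{generic}
There is a non-zero $\Theta\in\Lambda$, invariant under
$\gamma\mapsto\gamma^{-1}$, such that the following hold for all simple factors
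$M$ of $A$ and $j=1,2$.
\begin{itemize}
\item[(i)] If $\chi(\Theta)\neq0$, then every element of $\fS(M,R_j(\chi))$
deforms.
\item[(ii)] If $\ord_p\chi(\Theta)\leq B$, and the order of $\chi$ is large enough
in terms of $B$, then
\[
\dim\Sel(M,R_j(\chi))\leq\dim\fS(M,R_j(\chi)).
\]
\item[(iii)] The dimensions of the spaces $\Sel(A,R_1(\chi))$, for $\chi$ of
large enough order, are bounded.
\end{itemize}
\end{proposition}

\begin{proof}
We may replace $\Theta$ by any non-zero multiple. So we may fix $M=(A,e)$, $j$ and
$\omega=\chi|_\Delta$, and ignore the invariance. By Lemma \ref{functor}, the
functor $R\mapsto\fS(A,R\otimes_OR_j^\circ(\omega))$ on finite $\Lambda$-modules,
with $R_j^\circ(\omega)$ taken over $O$, has the form $\Hom_\Lambda(X,\cdot)$ for
a compact $\Lambda$-module $X$. By the same lemma and Nakayama's lemma, $X$ is
finitely generated.

Choose $a$ with $\tilde e=p^ae\in\End(A)\otimes O$, and let $r$ be the rank of
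$\tilde eX$. There is a free submodule $X_0\subset\tilde eX$ of rank $r$, and a
non-zero $\Theta$ with $\Theta\tilde eX\subset X_0$. Thus $\tilde eX$ becomes free
after inverting $\Theta$. If $\chi(\Theta)\neq0$, it follows that
$\fS(M,R_j(\chi))=L^r$ and $\fS(M,R_j(\chi)[\delta])=L[\delta]^r$, compatibly with
reduction. This proves (i).

For (ii), fix an integer $N>B+a+2$, and put $R=R_j^\circ(\chi)/p^N$ and
$Y=\Sel(A,R_j^\circ(\chi))$. The endomorphism $\chi(\Theta)\tilde e$ of
$\fS(A,R)=\Hom_\Lambda(X,\OO_L/p^N)$ factors through $(\OO_L/p^N)^r$. So every
subquotient of its image can be generated by $r$ elements over $\OO_L$.

Suppose that $\dim\Sel(M,R_j(\chi))>r$. Choose $v_0,\ldots,v_r\in Y$ which lie in
this space and form part of a basis of $Y$ modulo torsion. By Lemma \ref{deep},
the classes $p^2v_i$ modulo $p^N$ come from $\fS(A,R)$ when $\chi$ has large
order. Since $Y$ is saturated, $Y/p^N$ injects into $H^1(K,A_R)$. The elements
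$p^2\chi(\Theta)\tilde ev_i$ span a submodule of $Y/p^N$ which maps onto
\[
\big(p^{a+2}\chi(\Theta)\OO_L/p^N\OO_L\big)^{r+1}.
\]
This needs $r+1$ generators, a contradiction.

The same argument, with $N=3$ and without the factor $\chi(\Theta)\tilde e$,
bounds $\dim\Sel(A,R_1(\chi))$ by the number of generators of $X$. This is (iii).
\end{proof}

\subsection{A reciprocity law}

Fix $M$, $\chi$ and $j$. Put $R=R_j$ and $\psi=\chi(1+\eps d)$, and set
\[
V=V(M)\otimes_LR(\psi),\qquad V'=V(M^t)\otimes_LR(\psi^{-1}).
\]
The substitution $\eps\mapsto-\eps$ identifies $R(\psi^{-1})$ with
$R_j(\chi^{-1})$. We have an equivariant $R$-bilinear map
$\kappa:V\times V'\to U\otimes R$, where $\Gal_K$ acts on the target through $U$.

Let $v=(c,z,(a_\fP))\in\fS(M,R(\psi))$ and
$v'=(c',z',(a'_\fP))\in\fS(M^t,R(\psi^{-1}))$. Let $\bE$ be the affine space $V$
with the action $a\mapsto ga+c(g)$. The point $u_i=-a_{\fP_i}$ is fixed by
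$D_{\fP_i}$. Define $\bE'$ and $u'_i$ in the same way. For $w\in U\otimes R$,
consider the map
\begin{equation}\label{Q}
Q:\bE\times\bE'\to U\otimes R,\qquad Q(a,a')=w+z(a')+z'(a)+\kappa(a,a').
\end{equation}
It is equivariant if and only if $gw-w=\xi(g)$, with $\xi$ as in (\ref{cup}).
Changing the representatives of $v$ and $v'$ amounts to moving the origins of
$\bE$ and $\bE'$.

\begin{proposition}\label{reciprocity}
If $v$ deforms, then $w$ can be chosen so that $Q$ is equivariant and
\[
Q(u_1,u'_1)=\tau\,Q(u_2,u'_2).
\]
\end{proposition}

\begin{proof}
Let $\Sigma$ be a finite $\tau$-stable set of places containing $S$, $\infty$ and
all places where $A$ does not have good ordinary reduction. We take it so large
that the ring $\OO_\Sigma$ of $\Sigma$-integers is principal.

{\em Step 1.} The class of $\xi$ in $T_p\mathrm{Br}(K)\otimes R$ is locally
trivial. Outside $S$ this is Lemma \ref{orthogonal}. At $\fP_i$ we may move the
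origins to $u_i$ and $u'_i$, and then $c$, $c'$ and $\xi$ vanish on $D_{\fP_i}$. By
the Hasse principle for the Brauer group, there is a $w$ making $Q$ equivariant.

For $x\notin\Sigma$ the cocycle $\xi$ vanishes on inertia. So $w$ lies in the
completed multiplicative group of $K_x^\ur$, tensored with $R$, and it has a
valuation $m_x\in R$. Modulo any power of $p$, the element $w$ is described by
finitely many elements of $(K^\sep)^\times$, so $m_x\to0$. If $\pi_x$ generates
the prime $x$ of $\OO_\Sigma$, then $\sum\pi_x\otimes m_x$ converges to an
invariant element of $U\otimes R$. Subtracting it from $w$, we may assume that all
$m_x$ are zero.

{\em Step 2.} Let $f\in\Hom(G,\ZZ_p)$ vanish on the decomposition groups of the
places in $\Sigma\smallsetminus S$, and let $\tilde v$ be a lift of $v$ in the
direction $f$. Formula (\ref{cup}) for $\tilde v$ and $v'$ gives a cocycle
$\xi+\delta\xi_1$ with values in $U\otimes R[\delta]$, twisted by $1+\delta f$.
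Subtracting the coboundary of $w$, we find that
\[
\eta(g)=\xi_1(g)-f(g)\,gw
\]
is a cocycle with values in $U\otimes R$. If we move the origins and keep $Q$
fixed, then $\xi+\delta\xi_1$ changes by the coboundary of some $b+\delta b_1$,
and $w$ changes by $b$. So the class of $\eta$ does not change. We compute its
local invariants.

If $x\notin\Sigma$, then $\eta$ is unramified at $x$ and takes values in the
completed units of $K_x^\ur$, by the end of \S\ref{STsection} and Step 1. Its
invariant is zero.

If $x\in\Sigma\smallsetminus S$, then $f$ vanishes locally. So locally
$\tilde v=v+\delta v_1$, where $v_1$ is Kummer over $K_x^\ur$, and
$\eta=\pm v_1\cup v'$. Its invariant is zero by Lemma \ref{orthogonal}.

At $\fP_i$ we move the origins to the fixed points provided by $\tilde v$ and
$v'$. Then $\eta(g)=-f(g)w_i$ on $D_{\fP_i}$, where $w_i=Q(u_i,u'_i)$. This is the
class of a cyclic algebra. Up to a universal sign, its invariant is the value of
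$f$ on the local Artin symbol of $\iota_i(w_i)$.

{\em Step 3.} Let $J$ be the pro-$p$ completion of $(K\otimes k_\fp)^\times$, and
let $w_S\in J\otimes R$ have the components $\iota_i(w_i)$, one for each place of
$S$. The invariants of $\eta$ add up to zero, so $f(w_S)=0$ for all $f$ as in
Step~2. Consider the pro-$p$ part of the quotient of $G$ by the decomposition
groups at $\Sigma\smallsetminus S$. It is a product of a finite group and copies
of $\ZZ_p$. By class field theory it is the quotient of $J$ by the images of
$\OO_\Sigma^\times\otimes\ZZ_p$ and $\OO_{k,\fp}^\times$. After subtracting an
element of $\OO_\Sigma^\times\otimes R$ from $w$, we may thus assume that $w_S$
comes from $k_\fp^\times$.

The two $k_\fp$-algebra maps $K\otimes k_\fp\to k_\fp^\sep$ now agree on $w_S$. In
other words, $\iota(w_1)=\iota(\tau w_2)$. Since $\iota$ is injective on $U$, the
proposition follows.
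\end{proof}

\subsection{Galois conjugates of the relation}

For a set on which $\Gal_K$ acts, a superscript $\tau$ denotes the same set with
$g$ acting as $\tau^{-1}g\tau$. If the order of $\chi$ is large enough, then:
\begin{itemize}
\item[(L1)] $V$ and $V'$ have no non-zero $D_\fP$-invariants, for $\fP\in S$;
\item[(L2)] $V\oplus V'^\tau$ and $V'\oplus V^\tau$ have no irreducible
constituent in common.
\end{itemize}
Indeed, $D_\fP$ has open image in $G$, and only finitely many characters of
$D_\fP$ occur in $T$ and $T'$. This gives (L1). For (L2), note that the order of
$\chi\chi^\tau$ divides $|\Pic(\OO_k)|$. A common constituent would therefore give,
on taking determinants, a fixed value for a fixed positive power of $\chi$. We
assume (L1) and (L2) in this subsection.

\begin{lemma}\label{orbit}
Suppose that $v$ deforms. After moving the origins, there are $\Gal_K$-stable
$L$-subspaces $\cN^+\subset V\oplus V'^\tau$ and $\cN^-\subset V'\oplus V^\tau$,
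containing the values of $(c,c'^\tau)$ and of $(c',c^\tau)$ respectively, such
that
\begin{equation}\label{identities}
z'(a)=\tau z(b'),\qquad z(a')=\tau z'(b),\qquad\kappa(a,a')=\tau\kappa(b,b')
\end{equation}
for all $(a,b')\in\cN^+$ and $(a',b)\in\cN^-$.
\end{lemma}

\begin{proof}
The product $\bE\times\bE'\times\bE^\tau\times\bE'^\tau$ is an affine space under
$W=V\oplus V'\oplus V^\tau\oplus V'^\tau$. On it we have the equivariant
polynomial map
\[
\Phi(a,a',b,b')=Q(a,a')-\tau Q(b,b'),
\]
whose values lie in a finite-dimensional $L$-vector space. By Proposition
\ref{reciprocity} its zero locus is not empty. This locus is stable under
$\Gal_K$, and hence under the Zariski closure $\bH$ of the image of $\Gal_K$ in
the affine group.

Take a Frobenius element at a place $x\notin\Sigma$. All its eigenvalues on $W$
are algebraic numbers of complex absolute value $q_x^{1/2}$, where $q_x$ is the
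size of the residue field. So it has a unique fixed point, which we take as the
origin. Every multiplicative relation between the eigenvalues has total degree
zero. Therefore the algebraic group generated by the semisimple part of this
element contains all homotheties $[t]$, and so does $\bH$. Letting $t\to0$, we see
that $\Phi$ vanishes at the origin.

Let $\cN\subset W$ be the group of translations in $\bH(L)$. It is stable under
homotheties and under $\Gal_K$, and $\Phi$ vanishes on it. For $g\in\Gal_K$, the
commutator $[t]g[t]^{-1}g^{-1}$ is the translation by $t-1$ times
$(c,c',c^\tau,c'^\tau)(g)$. So this vector lies in $\cN$. By (L2) we have
$\cN=\cN^+\oplus\cN^-$. The linear and the quadratic parts of $\Phi$ vanish
separately on $\cN$, which gives (\ref{identities}).
\end{proof}

Admissibility is used only in the next lemma.

\begin{lemma}\label{injective}
Let $\fp$ be admissible and $M$ mixed. Then the map $v\mapsto[c]\in H^1(K,V)$ is
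injective on $\fS(M,R_1(\chi))$.
\end{lemma}

\begin{proof}
If $[c]=0$ we may take $c=0$, and then $a_\fP=0$ by (L1). Now $z:V'\to U\otimes L$
is equivariant. If it is non-zero, then it is injective, since $V'$ is
irreducible. Let $x\notin S$, and apply Lemma \ref{multiplicative} to the
coordinates of $z$ in a $\QQ_p$-basis of $L$. We find that $V(M^t)$ injects into
$T'_0\otimes L$, so inertia at $x$ has finite image on $V(M^t)$. As this holds for
every $x\notin S$, it contradicts admissibility.
\end{proof}

\begin{theorem}\label{key}
Let $\fp$ be admissible, and let $\chi$ be a character of large order with
$\chi(\Theta)\neq0$. Suppose that $\fS(M,R_1(\chi))$ and
$\fS(M^t,R_1(\chi^{-1}))$ are both non-zero. Then $M(\chi)$ is self-dual, and at
least one of $\fS(M,R_2(\chi))$ and $\fS(M^t,R_2(\chi^{-1}))$ has dimension $1$.
\end{theorem}

\begin{proof}
All classes deform, by Proposition \ref{generic}, so Lemma \ref{orbit} applies to
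every pair $v,v'$.

{\em Step 1: $M$ is mixed.} Take $j=1$ and non-zero $v,v'$. Suppose that $V'=0$.
Then $z=0$, so $[c]\neq0$ by (L1), and therefore $\cN^+=V$. Also $v'\neq0$ means
that $z'\neq0$. This contradicts the first identity in (\ref{identities}). The
case $V=0$ is symmetric.

{\em Step 2: an isomorphism.} Let $j$ be $1$ or $2$, and let $v,v'$ be non-zero
modulo $\eps$. By Lemma \ref{injective}, the projection of $\cN^+$ to $V$ is
non-zero modulo $\eps$. For $j=2$ the representation $V$ is a non-split extension
of $V/\eps V$ by itself, because a splitting would give $d=0$ on taking traces. So
in both cases $\cN^+$ projects onto $V$. Likewise it projects onto $V'^\tau$, and
$\cN^-$ projects onto $V'$ and onto $V^\tau$.

By Proposition \ref{monodromy}, the left and right kernels of $\kappa$ on
$V(M)\times V(M^t)$ are proper subrepresentations, hence zero. The same then holds
on $V\times V'$. The last identity in (\ref{identities}) now shows that, for
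$(a,b')\in\cN^+$, we have $a=0$ if and only if $b'=0$. Thus $\cN^+$ is the graph
of an $L$-linear equivariant isomorphism
\[
\alpha:V\stackrel{\sim}{\longrightarrow}V'^\tau,\qquad\text{with }\alpha\circ c=c'^\tau .
\]

{\em Step 3: the case $j=1$.} Here $\alpha$ is an isomorphism
$V(M(\chi))\cong V(M(\chi)^t)^\tau$. So $M(\chi)$ is self-dual, by Proposition
\ref{monodromy}. Fix $v'$ and let $v$ vary. By Schur's lemma $\alpha$ is unique up
to a scalar, so $[c]=\alpha^{-1}[c'^\tau]$ stays on a fixed line. Lemma
\ref{injective} gives $\dim\fS(M,R_1(\chi))=1$. By symmetry,
$\dim\fS(M^t,R_1(\chi^{-1}))=1$.

{\em Step 4: the case $j=2$.} Suppose that both spaces for $j=2$ have dimension at
least $2$. By left exactness and Step 3, they contain classes $v,v'$ which are
non-zero modulo $\eps$. Let $\alpha$ be given by Step 2. It maps the unique
irreducible subrepresentation $\eps V$ to $\eps V'^\tau$. By Schur's lemma,
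$\alpha(\eps a)=\lambda\eps\alpha(a)$ for some $\lambda\in L^\times$. So $\alpha$
is semilinear for the automorphism $\eps\mapsto\lambda\eps$ of $R$.

Let $m=\dim V(M)$. The determinants of $V$ and $V'^\tau$ over $R$ are $L$-valued
characters multiplied by $1+m\eps d$ and by $1-m\eps d$, respectively, because $d$
is invariant under $\tau$. Hence $\lambda=-1$. For $a\in V$ and $(a',b)\in\cN^-$ we
obtain
\[
\eps\kappa(a,a')=\kappa(\eps a,a')=\tau\kappa\big(b,\alpha(\eps a)\big)
=-\eps\,\tau\kappa\big(b,\alpha(a)\big)=-\eps\kappa(a,a').
\]
So $\eps\kappa=0$ on $V\times V'$, contrary to Proposition \ref{monodromy}.
\end{proof}

\subsection{Completing the proof of Theorem \ref{Main}}\label{completion}

Let $\Theta$ be as in Proposition \ref{generic}. We claim that $\chi$ is minimal
if $\ord_p\chi(\Theta)\leq B$ and the order of $\chi$ is large enough in terms
of $B$.

Let $M$ be a simple factor of $A$ with $r=\ord_{s=1}L(M(\chi),s)\geq1$. By the
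functional equation, $L(M^t(\chi^{-1}),s)$ also vanishes to order $r$.
Propositions \ref{comparison} and \ref{generic} show that $\fS(M,R_j(\chi))$ and
$\fS(M^t,R_j(\chi^{-1}))$ both have dimension at least $\min(j,r)$. By Theorem
\ref{key}, $M(\chi)$ is self-dual and $r=1$. Its sign is therefore $-1$. Summing
over $M$ proves the claim.

Parts (a) and (c) now follow from Lemma \ref{counting}. For (b) we use
(\ref{decomp}). The characters covered by the claim contribute exactly
$\rho(A,\chi)$, by Proposition \ref{comparison}. There are $O(h_n/n)$ other
characters of large order, and each contributes $O(1)$, by Proposition
\ref{generic}(iii). Finally, there are $O(h_n/n^2)$ characters of bounded order.
Each contributes at most the degree of its $L$-function, which is $O(n)$ by the
Grothendieck--Ogg--Shafarevich formula. As $\rho(A,\chi)\leq2\dim A$, this proves
(b). \qed

\section{Application to Heegner points}\label{HeegnerSection}

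Let $E$, $K$ and $\fp$ be as in Theorem \ref{Heegner}. The curve $E$ is not
isotrivial. So it is ordinary, it is its own unique simple factor over $K$, and
$T\cong T'$ has rank one. We first remove the hypothesis of admissibility.

\begin{proposition}\label{allprimes}
For all but $O(h_n/n)$ characters $\chi$ of $G_n$, we have
$\ord_{s=1}L(E/K,\chi,s)\leq1$.
\end{proposition}

\begin{proof}
By Theorem \ref{Main} we may assume that $\fp$ is not admissible. By Igusa's
theorem \cite{Igusa}, inertia has infinite image on $T$ at a place of potentially
supersingular reduction. So at every $x\notin S$ the reduction of $E$ is
potentially ordinary or potentially multiplicative. Let $\Sigma$ be as in the
proof of Proposition \ref{reciprocity}, and put $Y=\mathrm{Spec}\,\OO_\Sigma$.

For finite $R$, let $\fU(R)$ be the first cohomology group over $Y$ of the
multiplicative part of $E_R$. It consists of the pairs $(0,z)$ for which $z$ takes
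unit values at all $x\notin\Sigma$. This functor is left exact and has finite
values. As in Proposition \ref{generic}(i), we may replace $\Theta$ by a multiple
so that all elements of $\fU(R_j(\chi^{\pm1}))$ deform within $\fU$ whenever
$\chi(\Theta)\neq0$.

A place $x$ above $\fn$ is split over $k$. So its Frobenius $\sigma_x$ has
infinite order in $G$: otherwise some power of $x$ would have a generator $y$ with
$y/\tau y\in\OO_K^\times$. We may therefore also assume that $\Theta$ is divisible
by $\sigma_x^{2|\Delta|}-1$ for these $x$.

Let $\chi$ have large order, with $\chi(\Theta)\neq0$. By Lemma \ref{counting} and
Propositions \ref{comparison} and \ref{generic}(ii), it is enough to show that
$\dim\fS(E,R_2(\chi))\leq1$.

{\em Step 1.} For $j=1,2$ and $x\in\Sigma\smallsetminus\{\infty\}$, we have
$H^0(K_x,V)=H^0(K_x,V')=0$. In $S$ this is (L1). At potentially ordinary places it
follows from weights. At potentially multiplicative places it holds because the
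local character on $T$ has order at most $2$, while $\chi(\sigma_x)^2\neq1$. At
$\infty$ both $T$ and $\chi$ are trivial, so these groups have dimension $1$.

For a finite \'etale $p$-primary sheaf $P$ on $Y$, with Cartier dual $P^D$, the
group $H^1(Y,P^D)$ is dual to $H^2_c(Y,P)$ \cite{DH}. The groups $H^1_c(Y,P)$ and
$H^2_c(Y,P)$ have the same order. Indeed, they are the invariants and the
coinvariants of Frobenius on the finite geometric group $H^1_c$, and the other
geometric groups vanish. Passing to the limit gives
\begin{equation}\label{euler}
\dim\fU(R_j(\chi))=\dim H^1_c(Y,V')=1+\dim H^1_0(V'),
\end{equation}
where $H^1_0$ denotes the classes on $Y$ which are locally trivial at all places
of $\Sigma$.

{\em Step 2.} We show that $H^1_0(V')=0$. If not, take the least $j$ for which
there is a non-zero class $c'$ in this group. By (\ref{euler}) there is a
$z\in\fU(R_j(\chi))$ which is non-zero modulo $\eps$, and hence injective on $V'$.
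The proofs of Proposition \ref{reciprocity} and Lemma \ref{orbit} apply to $z$ and
$c'$, with $V$ replaced by $0$ and with $\xi(g)=z(c'(g))$. In place of Lemma
\ref{orthogonal} one uses that $c'$ is locally trivial in $\Sigma$, and that $\xi$
is unramified with unit values outside $\Sigma$. The second identity in
(\ref{identities}) says that $z$ vanishes on $\cN^-\subset V'$. So $\cN^-=0$ and
$[c']=0$, a contradiction. Thus $\dim\fU(R_2(\chi))=1$. Replacing $\chi$ by
$\chi^{-1}$, we also get $H^1_0(V)=0$.

{\em Step 3.} Let $v=(c,z,(a_\fP))\in\fS(E,R_2(\chi))$. Over a strictly henselian
field where $E$ has good ordinary or split multiplicative reduction, $\Ver$ is
surjective on points. So at every $x\notin S$ the cocycle $c$ vanishes on an open
subgroup of inertia. By Step 1, it is then locally trivial at every
$x\in\Sigma\smallsetminus\{\infty\}$.

At $\infty$ the cocycle $c$ is unramified, and $\kappa$ is given by the Tate
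parameter $q_E$. Taking valuations in (\ref{pairs}) gives
$\eps\,d(g)\ord_\infty(z)=c(g)\ord_\infty(q_E)$. So $c$ is locally the coboundary
of $\ord_\infty(z)/\ord_\infty(q_E)$. We conclude that $[c]\in H^1_0(V)=0$. By
(L1), $v$ comes from $\fU(R_2(\chi))$, which has dimension $1$.
\end{proof}

We now recall the Heegner points of \cite[\S4]{Breuer07}. Let
$\pi:X_0(\fn)\to E$ be a parametrization over $k$ by the Drinfeld modular curve.
Choose an ideal $\mathfrak N\subset\OO_K$ with $\OO_K/\mathfrak N\cong\OO_k/\fn$.
The lattices $\OO_m\subset(\mathfrak N\cap\OO_m)^{-1}$ define a point
$x_m\in X_0(\fn)(K_m)$, and we put $P_m=\pi(x_m)$. Let $\chi$ be a character which
is trivial on $\Pic(\OO_k)$ and has conductor $\fp^m$, with $m\geq1$. The
$\chi$-component in Theorem \ref{Heegner} is
\[
P_\chi=\sum_{\sigma\in G_m}\chi(\sigma)^{-1}\sigma P_m\ \in\ E(H_m)\otimes\CC .
\]

\begin{lemma}\label{GZ}
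The sign of $L(E/K,\chi,s)$ is $-1$. If $L'(E/K,\chi,1)\neq0$, then $P_\chi\neq0$.
\end{lemma}

\begin{proof}
The automorphic representation of $E$ is Steinberg at $\infty$, where $K$ is not
split and $\chi$ is trivial. At every other place either $K$ is split or the
representation is unramified. By the theorem of Tunnell and Saito, the quaternion
algebra whose representations carry non-zero local toric periods is ramified at
$\infty$ only, and the sign is $-1$; see \cite[\S1.3]{Qiu}. The corresponding
curves are the Drinfeld modular curves.

Let $\Pi=\bigotimes\Pi_x$ be the representation formed by the homomorphisms from
their Jacobians to $E$, tensored with $\CC$. For $\phi\in\Pi$, let $P(\phi)$ be
the $\chi$-component of the image of a fixed CM point. Qiu's formula
\cite[Thm.~1.2.1]{Qiu} expresses the N\'eron--Tate pairings of these points as
$L'(E/K,\chi,1)$ times a non-zero constant times the product of the local periods.
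So the map $\phi\mapsto P(\phi)$ is non-zero. By local multiplicity one it is a
non-zero vector times a product of local toric functionals $\ell_x$.

Up to a non-zero factor, $P_\chi=P(\otimes\phi_x)$, where for $x\neq\infty$ the
vector $\phi_x$ is the new vector fixed by the units of an Eichler order of level
$\fn$ which meets $K_x$ in $\OO_{m,x}$. (The base points used to map the curve to
its Jacobian are defined over $K_0$, so they do not affect the $\chi$-component.)
It remains to check that $\ell_x(\phi_x)\neq0$, as in \cite{GP}. At $\infty$ the
representation has dimension one. For $x\mid\fn$ the functional is the normalized
Hecke integral with an unramified character, and this is non-zero on the new
vector.

For the other $x$, applying $\ell_x$ to the translates of the spherical vector
gives a non-zero Hecke eigenfunction on the vertices of the Bruhat--Tits tree. It
is equivariant under $K_x^\times$, which acts transitively on the vertices of any
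given conductor $x^i$. Let $x^{i_0}$ be the conductor of $\chi$ at $x$. The
function vanishes for $i<i_0$, because $\chi$ is non-trivial on the stabilizers.
If $i\geq i_0$, it is constant on those neighbours of a vertex of conductor $x^i$
which have conductor $x^{i+1}$, since the stabilizer permutes them transitively.
So if it vanished for $i=i_0$, the Hecke relation would make it vanish everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Heegner}]
Part (a) follows from Proposition \ref{allprimes} and Lemma \ref{GZ}. The non-zero
points $P_\chi$ lie in distinct eigenspaces, and $[H_n:K]\asymp h_n$. So the
conjugates of the points $\mathrm{Tr}_{K_m/H_m}P_m$, for $m\leq n$, generate a
group of rank at least $(1-O(1/n))[H_n:K]$. In the other direction, the count in
\S\ref{completion}, restricted to the characters of $\Gal(H_n/K)$, shows that the
corank of $\Sel_{p^\infty}(E/H_n)$ is at most $(1+O(1/n))[H_n:K]$. The rank of
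$E(H_n)$ lies between these two numbers.
\end{proof}

\begin{remark}
The points studied in \cite[\S4]{Breuer07} are the traces
$y_n=\sum_{\sigma\in\Delta}\sigma P_n$. They are shown there to generate a group
of infinite rank, provided that all primes other than $\fp$ which ramify in $K$
are principal, and it is suggested that this proviso is superfluous. Theorem
\ref{Heegner} confirms this for $\fp\nmid\fn$. For large $n$ there are
$(1-|\fp|^{-1})h_n/|\Delta|$ characters of conductor $\fp^n$ which are trivial on
$\Delta$, and $y_n$ has a non-zero component at all but $O(h_n/n)$ of them. Thus
the $y_n$ with $n$ large are linearly independent, and the conjugates of a single
$y_n$ already generate a group of rank $\gg|\fp|^n$.
\end{remark}

\end{document}
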